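% Claude. Autonomous unpublished manuscript
\magnification=1200
\baselineskip=15pt
\def\G{{\cal G}}
\def\Y{{\cal Y}}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\Gm{{\bf G}_{\rm m}}

\centerline{\bf Linear equations over multiplicative modules,}
\centerline{\bf and Frobenius families in zero characteristic}
\bigskip
\noindent
{\bf Abstract.} {\it Let $K$ be a function field of zero characteristic with an endomorphism $\sigma$ such that only the constants lie in every $\sigma^e(K)$; an example is composition with a rational function of degree at least $2$. We prove a Mordell-Lang theorem for the subgroups $\Gamma$ of $K^*$ that have finite rank as $\Z[\sigma]$-modules, and so usually infinite rank as groups. The points over $\Gamma$ of any subvariety $V$ of $\Gm^n$ fall into finitely many families, each involving at most $\dim V$ independent powers of $\sigma$. For linear $V$ over $\overline\Q(t)$ the families can be computed. The method also shows that the number of terms in the iterates of a non-invertible endomorphism of projective space tends to infinity, unless the endomorphism is a quotient of a monomial map.}
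\bigskip
\noindent
{\tt 2020 MSC codes.} 11D04, 11D72, 11G35, 12H10, 37P55.
\bigskip
\bigskip
\noindent
{\bf 1. Introduction.} In 2004 Masser [Mass] found that in positive characteristic the solutions of a linear equation in $n$ variables over a finitely generated multiplicative group can involve $n-1$ independent Frobenius maps. In the same year Moosa and Scanlon [MS] described the corresponding sets on subvarieties of semiabelian varieties over finite fields, and in 2007 Derksen [De] met them again as zero sets of recurrences. Derksen and Masser [DM1] then gave a complete and effective solution for linear varieties. Throughout this work the Frobenius families are what distinguishes positive characteristic from zero characteristic.
\medskip
Our purpose is to show that the same structure theory holds in zero characteristic. It needs only an endomorphism of the field whose iterated images shrink to the constants, and a group which has finite rank over this endomorphism. For Frobenius the last condition means finite rank in the ordinary sense. In zero characteristic it is far weaker, and so we obtain a Mordell-Lang theorem for a large class of groups of infinite rank.
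\medskip
The classical theory concerns the equation
$$a_1x_1+\cdots+a_nx_n~=~1. \eqno(1.1)$$
A solution is non-degenerate if no non-empty subsum of the left-hand side vanishes. The next result is due to Evertse [E] and van der Poorten and Schlickewei [PS] for finitely generated groups. For finite rank see Laurent [L] and [ESS].
\bigskip
\noindent
{\bf Theorem A.} {\it Let $a_1,\ldots,a_n$ be non-zero elements of a field of zero characteristic, and let $H$ be a multiplicative group of finite rank in this field. Then (1.1) has only finitely many non-degenerate solutions in $H^n$. More generally, the points of $H^n$ on a subvariety of $\Gm^n$ lie in finitely many translates of subtori contained in that subvariety.}
\bigskip
For infinite rank this fails at once. In ${\bf C}(t)$ take the group generated by $t$ and all the $1-t^{2^e}$. Then $x+y=1$ has the solutions
$$x=t^{2^e},~~y=1-t^{2^e}~~~~(e=0,1,2,\ldots), \eqno(1.2)$$
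and $x+y-z=1$ has the solutions
$$x=t^{s-r},~~~y=1-t^s,~~~z=t^{s-r}(1-t^r) \eqno(1.3)$$
with independent powers $r,s$ of $2$. Modulo $2$ these become the basic examples of [DM1]. The substitution $t\mapsto t^2$ has taken the place of Frobenius, and over this substitution the group has just the two generators $t$ and $1-t$. But a general element of the group is a product of arbitrarily many factors with arbitrary exponents, so it is not clear that all solutions should be as simple as (1.2) and (1.3). We will see that they are.
\medskip
Let $k$ be algebraically closed of zero characteristic, let $K$ be an extension of finite transcendence degree, and let $\sigma$ be an endomorphism of $K$ fixing $k$ pointwise. Put $K_e=\sigma^e(K)$. Borrowing a word from ergodic theory, we call $\sigma$ {\it exact} if
$$[K:K_1]<\infty,~~~~~\bigcap_{e=0}^\infty K_e~=~k. \eqno(1.4)$$
The first condition is automatic if $K$ is finitely generated over $k$. The main example is $K=k(t_1,\ldots,t_b)$ with $\sigma(f)=f\circ\varphi$ for an endomorphism $\varphi$ of ${\bf P}_b$ given by forms of degree $q\geq2$. This is exact because non-constant elements of $K_e$ have degree at least $q^e$. An example that is not finitely generated is the field of all the modular functions $j(2^ez)$ with $z\mapsto2z$. Except at one place in section 9, $\sigma$ will always be exact. We extend it to an automorphism of the algebraic closure $\Omega$ of $K$.
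\medskip
By a {\it module} we mean a subgroup $\Gamma$ of $K^*$ with $\sigma(\Gamma)\subseteq\Gamma$. A polynomial $P=\sum n_iX^i$ in $\Z[X]$ acts by $x^{P(\sigma)}=\prod\sigma^i(x)^{n_i}$. The words rank and generator, when applied to a module, refer to $\Z[X]$. The {\it radical} $\sqrt\Gamma$ consists of all $x$ in $K^*$ such that $x^{P(\sigma)}$ lies in $\Gamma$ for some $P\neq0$. It is a module of the same rank, and it contains $k^*$.
\medskip
Write $T=\Gm^n$. For a subvariety $V$ of $T$ over $\Omega$, let $V(\Gamma)$ be the set of its points with coordinates in $\Gamma$. We call $V$ linear if it is the intersection of $T$ with an affine subspace, and {\it isotrivial} if $V=\beta V_0$ with $\beta$ in $T(\Omega)$ and $V_0$ defined over $k$. The stabilizer of $V$ is the group of $s$ in $T$ with $sV=V$. As in [DM1], everything rests on a descent to proper subvarieties.
\bigskip
\noindent
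{\bf Descent Step.} {\it Let $\Gamma$ be a module of finite rank, and let $V$ be irreducible and of positive dimension, with trivial stabilizer.

\noindent
(a) If $V$ is not isotrivial, then $V(\Gamma)$ lies in finitely many proper subvarieties $W$ of $V$.

\noindent
(b) If $V$ is defined over $k$, then there are finitely many proper subvarieties $W$ of $V$ with
$$V(\sqrt\Gamma)~=~V(k)~\cup~\bigcup_W~\bigcup_{e=0}^\infty\sigma^e\bigl(W(\sqrt\Gamma)\bigr).$$
In both cases the $W$ can be taken defined over $K$, and linear if $V$ is linear.}
\bigskip
For example, all non-constant solutions of $x+y=1$ over $\sqrt\Gamma$ come from finitely many by applying powers of $\sigma$. Siksek and Visser [SV] asked for a classification of the three-term relations between products of cyclotomic polynomials $\Phi_m(t)$ and powers of $t$. If $m$ is restricted to the divisors of $m_0\ell^e~(e=0,1,\ldots)$ for a fixed $m_0$ and a fixed prime $\ell$, we see that there are only finitely many such relations up to $t\mapsto t^\ell$.
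\medskip
To describe the complete descent we adapt the bracket notation of [DM1]. For points $\pi_0,\ldots,\pi_h$ of $T(\Omega)$ put
$$(\pi_0,\pi_1,\ldots,\pi_h)~=~\{\pi_0\,\sigma^{e_1}(\pi_1)\cdots\sigma^{e_h}(\pi_h)~:~e_1,\ldots,e_h\geq0\}.$$
The following is our main result. The variety need not be linear.
\bigskip
\noindent
{\bf Theorem 1.} {\it Let $\sigma$ be exact, let $\Gamma$ be a module of finite rank, and let $V$ be any subvariety of $T$. Then $V(\Gamma)$ is covered by finitely many sets
$$(\pi_0,\pi_1,\ldots,\pi_h)\,Z(k)\,S(\Omega)~~~~~(0\leq h\leq\dim V),$$
each contained in $V$, where $Z$ is a subvariety of $T$ defined over $k$ and $S$ is a subtorus.}
\bigskip
For linear varieties and radicals the description is an equality.
\bigskip
\noindent
{\bf Theorem 2.} {\it Suppose in addition that $V$ is linear and defined over $K$. Then $V(\sqrt\Gamma)$ is a finite union of sets
$$(\pi_0,\pi_1,\ldots,\pi_h)\,Z(k)\,S(\sqrt\Gamma)~~~~~(0\leq h\leq\dim V)$$
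with $\pi_0,\ldots,\pi_h$ in $T(\sqrt\Gamma)$ and $Z,S$ as above. If $K=\overline\Q(t)$ and $\Gamma$ is given by finitely many generators, then these sets are effectively computable.}
\bigskip
For a single equation both $Z$ and $S$ disappear, and we get a direct analogue of Theorem A.
\bigskip
\noindent
{\bf Theorem 3.} {\it Let $\sigma$ be exact, let $\Gamma$ be a finitely generated module, and let $a_1,\ldots,a_n$ lie in $K^*$. Then the non-degenerate solutions of (1.1) in $\Gamma^n$ lie in finitely many sets $(\pi_0,\pi_1,\ldots,\pi_h)$, with $h\leq n-1$ and $\pi_0,\ldots,\pi_h$ in $T(\sqrt\Gamma)$, all of whose points satisfy (1.1).}
\bigskip
In particular the number of factors needed in a non-degenerate solution is bounded. The bound $n-1$ is the one in [DM1], and it is again best possible.
\medskip
There is an interpretation in terms of mixing. The group $\Gamma$ acts on the compact connected dual of the additive group of the ring $\Z[\Gamma]\subseteq K$, and a correlation of characters is non-zero precisely when a linear equation over $\Gamma$ holds. For $\Z^d$ acting on connected groups, Schmidt and Ward [SW] showed that mixing implies mixing of all orders, and Miles and Ward [MW] showed that this can fail in infinite rank. The solutions (1.2) give such a failure. Theorem 3 says that for finitely generated modules all failures come from independent powers of $\sigma$.
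\medskip
Our method has a second application. Let $\varphi$ be a dominant rational self-map of affine $b$-space over $k$. Its {\it number of terms} is the least total number of monomials needed to write its coordinates as quotients of polynomials, not necessarily coprime. We call $\varphi$ a {\it quotient of a monomial map} if $\varphi\circ\rho=\rho\circ\mu$ for a dominant rational map $\rho$ from $\Gm^b$ and a self-map $\mu$ of $\Gm^b$ whose coordinates are constants times Laurent monomials.
\bigskip
\noindent
{\bf Theorem 4.} {\it Suppose that $f\mapsto f\circ\varphi$ is exact; for example, that $\varphi$ is an endomorphism of ${\bf P}_b$ of degree at least $2$. If $\varphi$ is not a quotient of a monomial map, then the number of terms of the iterate $\varphi^e$ tends to infinity with $e$.}
\bigskip
For $b=1$ this is due to Fuchs and Zannier [FZ], whose bounds are explicit.
\medskip
The results closest to Theorems 1, 2 and 3 are in positive characteristic. Besides [MS] and [DM1] they include Hrushovski's theorem [H], the effective work of Adamczewski and Bell [AB] and of Bell, Ghioca and Moosa [BGM], and the extension to rings by Dong and Shafrir [DS]. The multiplicative groups there all have finite rank. We know of no earlier structure theorem of this kind in zero characteristic.
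\medskip
The proofs in [MS] and [DM1] use the finiteness of $G/G^p$ for a finitely generated group $G$. Our $\Gamma/\sigma(\Gamma)$ is usually infinite, and this is the main difficulty. We use instead the automorphisms $\tau$ of $\Omega$ that fix some $K_e$. For each such $\tau$ the quotients $\tau(x)/x$, with $x$ in $\Gamma$, form a group of finite rank, to which Theorem A applies. An ultrapower lets us use all the $\tau$ at once. Several ingredients are borrowed. The plan of the descent and the symmetrization in section 6 follow [De] and [DM1]. Passing to a large elementary extension, dividing by the stabilizer and intersecting families with submodules are familiar from [H] and [MS]. Unit equations are combined with conjugation over a subfield in [FZ].
\medskip
A word about effectivity. The algorithm of Theorem 2 is a terminating search; unlike [DM1] we give no explicit height bounds, and we claim nothing new for number fields. Some restriction like the one to radicals is needed. We will show that for arbitrary finitely generated submodules of $T(K)$ it is undecidable whether a linear variety has a point in the submodule. This is related to the undecidability of sums of recurrences in [DM2], and we use an encoding of Dong [Do].
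\medskip
The paper is arranged as follows. Section 2 introduces the automorphisms $\tau$ and section 3 the ultrapowers. Section 4 contains the key proposition on vanishing sums, and in section 5 we deduce a strong form of the Descent Step. The descent is iterated in section 6 and made effective in section 7. Theorem 4 is proved in section 8, and section 9 has the limitation results.
\bigskip
\bigskip
\noindent
{\bf 2. Conjugates.} Let $\G_e$ be the Galois group of $\Omega$ over $K_e$. These groups increase with $e$, and we write $\G$ for their union. Since $\sigma\G_e\sigma^{-1}=\G_{e+1}$, the group $\G$ is normalized by $\sigma$.
\bigskip
\noindent
{\bf Lemma 2.1.} {\it An element of $\Omega$ with finite $\G$-orbit lies in $k$.}
\bigskip
\noindent
{\it Proof.} The symmetric functions of the orbit lie in every $K_e$, so in $k$; and $k$ is algebraically closed.
\bigskip
For a module $\Gamma$ let $\Gamma_e$ be the group of all $x$ in $K^*$ having a positive power in $\Gamma K_e^*$. These groups decrease with $e$, and all contain $\Gamma$.
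\bigskip
\noindent
{\bf Lemma 2.2.} {\it Let $\Gamma$ be a module of rank $r$, and put $M=\Gamma\otimes\Q$. Then $M/\sigma^eM$ has dimension at most $er$ over $\Q$. For each $\tau$ in $\G_e$ the $\tau(x)/x$ with $x$ in $\Gamma_e$ form a group of finite rank.}
\bigskip
\noindent
{\it Proof.} Any $r+1$ elements $m_i$ of $M$ satisfy a non-trivial relation $\sum P_i(\sigma)m_i=0$. As $\sigma$ is injective on $M$, we can cancel powers of $X$ until some $P_i(0)\neq0$. So $M/\sigma M$ has dimension at most $r$, and the first assertion follows. The homomorphism $x\mapsto\tau(x)/x$ is trivial on $K_e^*$, and so the image of $\Gamma_e$ has rank at most $er$.
\bigskip
Let $N$ be the group of all $u$ in $\Omega^*$ whose class in the $\Q$-vector space $\Omega^*/k^*$ has finite $\G$-orbit. Then $\sigma(N)=N$. For $\sigma(t)=t^2$ this group contains $t$, and for Chebyshev polynomials it contains $t+\sqrt{t^2-1}$.
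\bigskip
\noindent
{\bf Lemma 2.3.} {\it Elements of $N$ that are multiplicatively independent modulo $k^*$ are algebraically independent over $k$. So $N/k^*$ has finite dimension, and $\G$ acts on it through a finite group. Any class in $N/k^*$ fixed by $\G_0$ is fixed by $\G_1$.}
\bigskip
\noindent
{\it Proof.} Let $u_1,\ldots,u_m$ be such elements. Some subgroup $\G'$ of finite index in $\G$ multiplies each $u_i$ by constants. If they are algebraically dependent, take a linear relation over $k$ between as few monomials in them as possible. Any $\tau$ in $\G'$ takes this to a relation between the same monomials, which must be proportional to the first. So the quotient of two of the monomials is fixed by $\G'$, and by Lemma 2.1 it is constant. This is a contradiction.
\medskip
The dimension of $N/k^*$ is therefore at most the transcendence degree of $K$, and a subgroup of finite index in $\G$ fixes a basis. Finally let $N_e$ be the subspace fixed by $\G_e$. Then $\sigma(N_0)=N_1\subseteq N_0$, and comparing dimensions gives $N_1=N_0$.
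\bigskip
\bigskip
\noindent
{\bf 3. Ultrapowers.} Fix a set $I$ with an ultrafilter; the phrase ``almost all" will refer to this ultrafilter. Let $\tilde\Omega$ be the field of all families of elements of $\Omega$ indexed by $I$, two being identified if almost all their components agree. It contains $\Omega$, and $\G$ acts on it componentwise. For a subset $H$ of $\Omega$ write $\tilde H$ for the set of elements with almost all components in $H$.
\medskip
Let $Q$ be the subfield of $\tilde\Omega$ consisting of the elements with finite $\G$-orbit. It contains $\tilde k$, and $Q\cap\Omega=k$ by Lemma 2.1.
\bigskip
\noindent
{\bf Lemma 3.1.} {\it A subfield $F$ of $\tilde\Omega$ stable under $\G$ is linearly disjoint from $Q$ over $F\cap Q$. In particular $\Omega$ and $Q$ are linearly disjoint over $k$.}
\bigskip
\noindent
{\it Proof.} Given elements of $Q$ that are dependent over $F$, take a shortest relation $\sum f_iz_i=0$ between them, with one coefficient equal to 1. A subgroup of finite index in $\G$ fixes all the $z_i$. By uniqueness it fixes all the $f_i$, which therefore lie in $F\cap Q$.
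\bigskip
Let $A$ be the union of the $\tilde H$ over all subgroups $H$ of $\Omega^*$ of finite rank. This is a group containing $\Omega^*$ and stable under $\G$. As $\Omega$ is algebraically closed, $A/\Omega^*$ is torsion-free. Let $R=\Omega[A]$ be the subring of $\tilde\Omega$ generated by $A$, and let $E$ be its quotient field.
\bigskip
\noindent
{\bf Lemma 3.2.} {\it Elements of $A$ in different classes modulo $\Omega^*$ are linearly independent over $\Omega$.}
\bigskip
\noindent
{\it Proof.} Take a shortest relation and divide by one of its terms. Almost all components then give non-degenerate solutions of a fixed equation (1.1) in a fixed group of finite rank. By Theorem A there are only finitely many of these, so one of them occurs for almost all indices. Thus the quotients of the terms lie in $\Omega^*$, a contradiction.
\bigskip
Since $\Omega^*$ is divisible, it is a direct factor of $A$, and Lemma 3.2 identifies $R$ with the group algebra of $A/\Omega^*$. We will use three standard consequences. The units of $R$ are the elements of $A$. For any group $B$ between $\Omega^*$ and $A$, the ring $R$ is free over $\Omega[B]$, with representatives of $A/B$ as a basis. And if $B/\Omega^*$ is finitely generated, then $\Omega[B]$ is a ring of Laurent polynomials, so has unique factorization.
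\medskip
Put $A_0=A\cap Q$.
\bigskip
\noindent
{\bf Lemma 3.3.} {\it Suppose that $f\neq0$ lies in $E$, and that $\tau(f)/f$ lies in $A$ for all $\tau$ in a subgroup $\G'$ of finite index in $\G$. Then $f=uz$ with $u$ in $A$ and $z$ in $k(A_0)$. Further $E\cap Q=k(A_0)$.}
\bigskip
\noindent
{\it Proof.} Write $f=F/F'$ with $F,F'$ coprime in some Laurent polynomial ring $\Omega[B]$. Then $F'$ is not a zero divisor modulo $F$, and by freeness this remains true in $R$. For $\tau$ in $\G'$ we have $\tau(F)F'=aF\tau(F')$ with $a$ in $A$, so $F$ divides $\tau(F)$ in $R$. The same holds for $\tau^{-1}$, and so $\tau(F)$ divides $F$. Hence $\tau(F)/F$ lies in $A$.
\medskip
By Lemma 3.2 we can write $F=u_1+\cdots+u_m$, uniquely up to order, with $u_1,\ldots,u_m$ in different classes of $A/\Omega^*$. So $\tau$ permutes these terms up to a common factor, and therefore permutes the finite set of quotients $u_i/u_j$. These quotients thus lie in $A_0$, and $F/u_1$ lies in $k(A_0)$. The same argument applies to $F'$, and the first assertion follows.
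\medskip
If $f\neq0$ lies in $E\cap Q$, we can take $\G'$ as its stabilizer. Then $u=f/z$ lies in $A_0$, so $f$ lies in $k(A_0)$. The opposite inclusion is clear.
\bigskip
\noindent
{\bf Lemma 3.4.} {\it The group $A_0$ is contained in $\tilde N$.}
\bigskip
\noindent
{\it Proof.} Let $u$ in $\tilde H$ have an orbit with $d$ elements, where $H$ has finite rank. Let $U$ be the finite-dimensional subspace of $\Omega^*/k^*$ spanned by $H$. As $\Omega$ is algebraic over $K_e$, the elements of $\G_e$ induce only finitely many linear maps from $U$ to $\Omega^*/k^*$. So the set $U_e$ of vectors having at most $d$ images under $\G_e$ is a finite union of subspaces. For the same reason, for each $e$ almost all components of $u$ have their classes in $U_e$. The $U_e$ are Zariski closed in $U$ and decrease with $e$, so they are eventually constant. Their final value consists of vectors with at most $d$ images under $\G$, and so lies in $N/k^*$.
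\bigskip
\bigskip
\noindent
{\bf 4. A proposition.} Let $\Y$ be the group of all $y\neq0$ in $\tilde\Omega$ such that $\tau(y)/y$ lies in $A$ for every $\tau$ in $\G$. It contains $A$. By Lemma 2.2 it also contains the intersection of the $\tilde\Gamma_e$ for any module $\Gamma$ of finite rank.
\bigskip
\noindent
{\bf Proposition.} {\it Suppose that $y_1+\cdots+y_m=0$ with $y_1,\ldots,y_m$ in $\Y$. Then the sum of the $y_i$ in any one class modulo $\Omega^*Q^*$ is zero.}
\bigskip
We first treat a related situation.
\bigskip
\noindent
{\bf Lemma 4.1.} {\it Suppose that $z_1u_1+\cdots+z_mu_m=0$ with $z_i$ in $Q$ and $u_i$ in $A$. Then the subsum over the $u_i$ in any one class modulo $\Omega^*A_0$ is zero.}
\bigskip
\noindent
{\it Proof.} The $u_i$ lie in $E$. By Lemmas 3.1 and 3.3 the linear relations between them over $Q$ are spanned by those over $k(A_0)$. For the latter the assertion follows on clearing denominators, because representatives of $A/B$ are linearly independent over $\Omega[B]$ for $B=\Omega^*A_0$.
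\bigskip
\noindent
{\it Proof of the Proposition.} The space of linear relations between the $y_i$ over $E$ is spanned by relations of minimal support. Let $\sum_{i\in J}f_iy_i=0$ be one of these. Applying $\tau$ in $\G$ gives
$$\sum_{i\in J}\tau(f_i){\tau(y_i)\over y_i}\,y_i~=~0.$$
This too has coefficients in $E$ and support $J$, so it is proportional to the original relation. Hence for $i,j$ in $J$ the quotient $z=f_iy_i/(f_jy_j)$ is fixed by $\G$. Then $f_j/f_i=y_i/(y_jz)$ lies in $E\cap\Y$, and Lemma 3.3 shows that $y_i/y_j$ lies in $AQ^*$.
\medskip
So each relation of minimal support involves just one class modulo $AQ^*$. It follows that in any relation over $E$, and in particular in $y_1+\cdots+y_m=0$, the subsum over each such class is zero. Divide one of these subsums by one of its terms. It then has the form in Lemma 4.1, and so splits into vanishing subsums each within a single class modulo $\Omega^*Q^*$. This proves the Proposition.
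\bigskip
For part (b) of the Descent Step we must pass from finite orbits to fixed points. The next result does this up to constants.
\bigskip
\noindent
{\bf Lemma 4.2.} {\it If $y$ lies in $\Y\cap Q\cap\tilde K$, then $\tau(y)/y$ lies in $k$ for every $\tau$ in $\G_1$.}
\bigskip
\noindent
{\it Proof.} Let $y_1,\ldots,y_d$ be the orbit of $y$, and put $u=y^d/(y_1\cdots y_d)$. Then $u$ lies in $A_0$ and is fixed by $\G_0$. By Lemma 3.4 almost all its components lie in $N$. As $\G_0$ acts on $N/k^*$ through a finite group, almost all their classes are fixed by $\G_0$, and so by $\G_1$ thanks to Lemma 2.3. Thus for $\tau$ in $\G_1$ the element $(\tau(y)/y)^d=\tau(u)/u$ lies in $\tilde k$, and hence so does $\zeta=\tau(y)/y$. Some positive power $\tau^m$ is the identity on the normal closure of $K$ over $K_1$. Therefore $\zeta^m=1$, and $\zeta$ lies in $k$.
\bigskip
\bigskip
\noindent
{\bf 5. Proof of the Descent Step.} With section 7 in mind we prove a stronger statement, in which $\Gamma$ is enlarged to some $\Gamma_e$. Say that a subset of $V$ is {\it small} if it lies in finitely many proper subvarieties of $V$. If $V$ is linear, we require these subvarieties to be linear.
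\bigskip
\noindent
{\bf Lemma 5.1.} {\it Let $\Gamma$ and $V$ be as in the Descent Step.

\noindent
(a) If $V$ is not isotrivial, then $V(\Gamma_e)$ is small for some $e$.

\noindent
(b) If $V$ is defined over $k$, then $V(\Gamma_e)\setminus T(K_1)$ is small for some $e$.}
\bigskip
\noindent
{\it Proof.} Write $I_e$ for the set in question, and suppose that no $I_e$ is small. The $I_e$ decrease, so there is an ultrafilter on $I=V(K)$ containing every $I_e$ and no small set. Let $y$ be the point of $T(\tilde\Omega)$ whose component at the index $x$ is $x$ itself. Its coordinates lie in $\Y\cap\tilde K$. A polynomial over $\Omega$ vanishes at $y$ if and only if it vanishes on $V$. (If $V$ is linear, then here and in the rest of the proof we consider only polynomials of degree at most 1.)
\medskip
Let $\Lambda$ be the group of $\lambda$ in $\Z^n$ for which the monomial $y^\lambda$ lies in $\Omega^*Q^*$. Take any polynomial vanishing on $V$, and split it according to the classes of its exponents modulo $\Lambda$. By the Proposition each part vanishes at $y$, and so on $V$. Thus $V$ is stable under every $s$ in $T$ with $s^\lambda=1$ for all $\lambda$ in $\Lambda$. As the stabilizer is trivial, $\Lambda=\Z^n$.
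\medskip
So $y=\beta z$ with $\beta$ in $T(\Omega)$ and $z$ in $T(Q)$. By Lemma 3.1 the polynomials over $\Omega$ vanishing at $z$ are spanned by those over $k$. Hence $V_0=\beta^{-1}V$ is defined over $k$. In case (a) this is already a contradiction.
\medskip
In case (b) we have $V=\tau(\beta)V_0$ for every $\tau$ in $\G$. So $\tau(\beta)/\beta$ stabilizes $V$ and equals 1. By Lemma 2.1, $\beta$ lies in $T(k)$, and therefore $y$ lies in $T(Q)$. Now take $\tau$ in $\G_1$. By Lemma 4.2 we have $\tau(y)=\zeta y$ with $\zeta$ in $T(k)$. As $V$ is defined over $k$, the point $\tau(y)$ lies on $V$, and so $y$ lies on $V\cap\zeta^{-1}V$. This intersection cannot be proper. So $\zeta$ stabilizes $V$, and $\tau(y)=y$. Since $\G_1$ induces only finitely many embeddings of $K$, almost all points of $I$ lie in $T(K_1)$. This contradicts the choice of the ultrafilter, and the lemma is proved.
\bigskip
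Part (a) of the Descent Step is now clear. For part (b) apply the lemma to $\sqrt\Gamma$. By (1.4), a point $x$ of $V(\sqrt\Gamma)$ outside $T(k)$ is $\sigma^e(x')$ for some $e\geq0$ and some $x'$ in $T(K)\setminus T(K_1)$. The point $x'$ has coordinates in $\sqrt\Gamma$ by the definition of the radical, and it lies on $V$ because $V$ is defined over $k$. So $x'$ lies on one of the $W$. The opposite inclusion is obvious. Finally each $W$ can be replaced by the Zariski closure, or in the linear case the linear span, of its points over $K$.
\medskip
We record one more remark. If $V=\beta V_0$ is isotrivial, defined over $K$ and with trivial stabilizer, then $\beta$ lies in $T(K)$; for $\tau(\beta)/\beta$ stabilizes $V$ whenever $\tau$ lies in $\G_0$.
\bigskip
\bigskip
\noindent
{\bf 6. Proof of Theorems 1, 2 and 3.} Iterating the descent produces exponents subject to inequalities. To remove these we use the following counterpart of Lemma 12.1 of [DM1].
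\bigskip
\noindent
{\bf Lemma 6.1.} {\it Let $a_1,\ldots,a_m,b_1,\ldots,b_m$ lie in $\Omega$. If $a_1\sigma^e(b_1)+\cdots+a_m\sigma^e(b_m)=0$ for infinitely many $e\geq0$, then this holds for all $e\geq0$.}
\bigskip
\noindent
{\it Proof.} As $\sigma$ fixes $k$, we may assume that the $b_i$ are linearly independent over $k$, and we then show that all $a_i=0$. Take a non-principal ultrafilter on the infinite set of $e$, and let $z_i$ have the components $\sigma^e(b_i)$. For $c$ in $K$ the element with components $\sigma^e(c)$ is fixed by $\G$. Applying this to the coefficients of the minimal polynomial of $b_i$ over $K$, we see that $z_i$ lies in $Q$. The $z_i$ are linearly independent over $k$, so by Lemma 3.1 over $\Omega$. But $\sum a_iz_i=0$.
\bigskip
\noindent
{\bf Lemma 6.2.} {\it If $V_0$ is defined over $k$ and contains $(\pi_0,\ldots,\pi_h)Z(k)S(k)$, then it contains $(1,\pi_0,\ldots,\pi_h)Z(k)S(\Omega)$.}
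\bigskip
\noindent
{\it Proof.} Let $F$ be a polynomial over $k$ vanishing on $V_0$, and fix $z$ in $Z(k)$ and $s$ in $S(k)$. Applying powers of $\sigma$ to the hypothesis gives
$$F\bigl(\sigma^{l_0}(\pi_0)\sigma^{l_1}(\pi_1)\cdots\sigma^{l_h}(\pi_h)zs\bigr)~=~0$$
whenever $l_1,\ldots,l_h\geq l_0\geq0$. As a function of any one $l_i$ the left-hand side has the form in Lemma 6.1. So the conditions $l_i\geq l_0$ can be removed one at a time. Finally $S(k)$ is Zariski dense in $S$.
\bigskip
We now prove Theorem 1 by induction on $\dim V$, for all $n$ and $\Gamma$ together. Dimension zero is trivial. Passing to the components of the Zariski closure of $V(\Gamma)$, we may assume that $V$ is irreducible with $V(\Gamma)$ dense, and so defined over $K$.
\medskip
Let $H$ be the stabilizer of $V$, and let $\psi$ be the quotient map to the torus $T/H$. It is given by monomials, so it preserves points over $\Gamma$ and commutes with $\sigma$. The variety $V'=\psi(V)$ has trivial stabilizer, and $V=\psi^{-1}(V')$. Further
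$$\psi^{-1}\bigl((\pi_0',\ldots,\pi_h')Z'(k)S'(\Omega)\bigr)~=~(\pi_0,\ldots,\pi_h)Z(k)S(\Omega),$$
where $\psi(\pi_i)=\pi_i'$, $Z=\psi^{-1}(Z')$, and $S$ is the identity component of $\psi^{-1}(S')$. This is because $\psi^{-1}(S')(\Omega)=H(k)S(\Omega)$. So we may assume that $V$ has trivial stabilizer and positive dimension.
\medskip
By part (a) of the Descent Step and the remark after it, $V=\beta V_0$ with $\beta$ in $T(K)$ and $V_0$ defined over $k$. Let $\Gamma'$ be the radical of the module generated by $\Gamma$ and the coordinates of $\beta$. Then $V(\Gamma)$ lies in $\beta V_0(\Gamma')$, and part (b) gives
$$V_0(\Gamma')~=~V_0(k)~\cup~\bigcup_W~\bigcup_{e=0}^\infty\sigma^e(W(\Gamma')). \eqno(6.1)$$
The set $V_0(k)$ has the required form with $h=0$. By induction $W(\Gamma')$ is covered by finitely many sets $(\pi_0,\ldots,\pi_h)Z(k)S(\Omega)$ inside $W$, with $h\leq\dim V-1$. The images of such a set under all $\sigma^e$ lie in $(1,\pi_0,\ldots,\pi_h)Z(k)S(\Omega)$, and by Lemma 6.2 this lies in $V_0$. Multiplying by $\beta$ completes the proof of Theorem 1.
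\medskip
For Theorem 2 we must also return from $\Gamma'$ to $\Gamma$. When $\Gamma=\sqrt\Gamma$, let us call a set $(\pi_0,\ldots,\pi_h)Z(k)S(\Gamma)$ with all $\pi_i$ in $T(\Gamma)$ a $\Gamma$-family of length $h$.
\bigskip
\noindent
{\bf Lemma 6.3.} {\it Let $\Gamma\subseteq\Gamma'$ be modules equal to their radicals. Then a $\Gamma'$-family of length $h$ meets $T(\Gamma)$ in a finite union of $\Gamma$-families of length at most $h$.}
\bigskip
\noindent
{\it Proof.} Write $T=T'\times S$. We may assume that all $\pi_i$ lie in $T'(\Gamma')$. As $\Gamma$ contains $k^*$, we just have to find the $e_1,\ldots,e_h$ for which $\pi_0\sigma^{e_1}(\pi_1)\cdots\sigma^{e_h}(\pi_h)$ lies in $T'(\Gamma)$.
\medskip
The $\Z[X]$-module $T'(\Gamma')/T'(\Gamma)$ is torsion-free. So the submodule generated by the $\pi_i$ embeds in some $\Q[X]^m$, say with $\pi_i$ going to a vector $P_i$ of degree at most $D$. With $e_0=0$ our condition becomes
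$$X^{e_0}P_0+X^{e_1}P_1+\cdots+X^{e_h}P_h~=~0.$$
Arrange the $e_i$ in increasing order, and divide them into clusters by cutting at each gap larger than $D$. The sum over each cluster must vanish separately. Within each cluster subtract the smallest exponent from all of them; what remains is at most $hD$. The corresponding products $\pi_0',\ldots,\pi_{h'}'$, where $\pi_0'$ comes from the cluster containing $e_0$, lie in $T'(\Gamma)$. They have only finitely many possibilities, and our point lies in $(\pi_0',\ldots,\pi_{h'}')$. Conversely this set lies both in $(\pi_0,\ldots,\pi_h)$ and in $T'(\Gamma)$.
\bigskip
We can now prove Theorem 2, apart from effectivity, again by induction on $\dim V$. Assume that $\Gamma=\sqrt\Gamma$.
\medskip
First we remove the stabilizer. Make the equations of $V$ homogeneous with a variable $x_0=1$. Join two of the indices $0,\ldots,n$ if they occur together in an equation of minimal support. This divides the indices into connected blocks, and $V$ is defined by equations each involving one block. An equation of minimal support is determined up to a factor by its support. So the stabilizer consists of the $s$ which, with $s_0=1$, are constant on each block. Choose one variable in each block, taking $x_0$ in its own block, and divide the others in the block by it. This monomial change of coordinates turns $V$ into $V'\times\Gm^j$ with $V'$ linear and with trivial stabilizer. We may therefore assume that $V$ has trivial stabilizer and positive dimension.
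\medskip
If $V(\Gamma)$ is small, we use induction. Otherwise $V=\beta V_0$ as before, and we have (6.1) with linear $W$. By induction and Lemma 6.2, the set $V(\Gamma')=\beta V_0(\Gamma')$ is a finite union of $\Gamma'$-families of length at most $\dim V$. Lemma 6.3 then finishes the proof.
\medskip
For Theorem 3, let $V$ be defined by (1.1) and let $x$ be a non-degenerate solution. Then $V$ cannot contain $xS(k)$ for a subtorus $S\neq1$. Indeed some coordinate would restrict to a non-trivial character of $S$, and by the independence of characters the terms $a_ix_i$ belonging to this character would sum to zero. So in Theorem 2 only the families with $S=1$ matter, and
$$x~=~\pi_0\,\sigma^{e_1}(\pi_1)\cdots\sigma^{e_h}(\pi_h)\,z$$
with $z$ in $Z(k)$. The coordinates of $z$ are constants in the finitely generated module spanned by $\Gamma$ and the coordinates of the $\pi_i$. These constants form a finitely generated group, because $\Z[X]$ is noetherian and $\sigma$ fixes them. By Theorem A the points $z$ lie in finitely many translates of subtori inside $Z$, and by what we have just seen only the trivial subtorus can occur. So there are finitely many $z$, and they can be absorbed into $\pi_0$.
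\bigskip
\bigskip
\noindent
{\bf 7. Effectivity.} In this section $k=\overline\Q$, $K=k(t)$ and $\sigma(f)=f\circ\varphi$ with $\varphi$ of degree at least 2. On divisors $\sigma$ acts by pull-back. A function lies in $K_e$ exactly when its divisor is the pull-back of a divisor under $\varphi^e$. So multiplicative independence modulo $K_e^*$ can be tested by linear algebra.
\bigskip
\noindent
{\bf Lemma 7.1.} {\it If $\Gamma$ is a finitely generated module of rank $r$, then $\sqrt\Gamma$ contains $r$ elements that are multiplicatively independent modulo $K_1^*$.}
\bigskip
\noindent
{\it Proof.} We use divisors with rational coefficients. Let $M$ be the $\Q[X]$-module spanned by the divisors of the generators; it has rank $r$. Let $M'$ consist of all $d$ with $\sigma^jd$ in $M$ for some $j\geq1$. We claim that $M'/M$ has finite dimension over $\Q$.
\medskip
Let $\Sigma$ be the set of zeros and poles of the generators, and let $O$ be the union of their forward orbits. The push-forward satisfies $\varphi_*\sigma=\deg\varphi$. Applying $\varphi_*^j$ to $\sigma^jd$ shows that any $d$ in $M'$ is congruent modulo $M$ to a divisor supported on $O$. So assume that $d$ itself is supported on $O$.
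\medskip
Now $O$ is the union of a finite set and finitely many disjoint infinite orbits. Hence all points $p$ of $O$ outside a fixed finite set have three properties: $p$ is not a critical value, it has only one preimage in $O$, and its forward orbit avoids $\Sigma$. Such a $p$ has a preimage $p_1$ outside $O$. Choose $p_j$ with $\varphi^{j-1}(p_j)=p_1$. The whole forward orbit of $p_j$ avoids $\Sigma$, so $p_j$ occurs in no element of $M$. But its coefficient in $\sigma^jd$ is a positive multiple of the coefficient of $p$ in $d$. So $p$ does not occur in $d$, and the claim follows.
\medskip
Thus $M'$ is finitely generated of rank $r$. As $\sigma$ is injective, $M'/\sigma M'$ has dimension $r$. Represent a basis by integral divisors. These have degree zero and so belong to functions $g_1,\ldots,g_r$, which lie in $\sqrt\Gamma$. If a product of powers of the $g_i$ lies in $K_1^*$, then its divisor is $\sigma d$ with $d$ necessarily in $M'$, and so the product is trivial.
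\bigskip
Elements independent modulo $K_1^*$ are independent over $\Z[X]$, by the cancellation used in Lemma 2.2. So $g_1,\ldots,g_r$ can be found by a search. We run through all finite lists of functions independent modulo $K_1^*$, and through all identities which would show that the list and $\Gamma$ have the same radical. By Lemma 7.1 this search terminates. It gives the rank, and the coordinates over $\Q(X)$ of the generators of $\Gamma$. Applied to larger finite sets, it decides membership of $\sqrt\Gamma$ and provides the vectors $P_i$ of Lemma 6.3.
\medskip
From now on $\Gamma_e$ is formed with $\sqrt\Gamma$. We can compute generators of $\Gamma_e/K_e^*$ as follows. By Lemma 2.2, $\Gamma_e$ consists of the $x$ having a positive power in $GK_e^*$, where $G$ is the group generated by the $\sigma^j(g_i)$ with $j<e$. Take a non-empty finite union of fibres of $\varphi^e$ that contains the critical points of $\varphi^e$ and the zeros and poles of the elements of $G$. On every other fibre the multiplicities of $x$ are constant. So after multiplying $x$ by an element of $K_e^*$ we may assume that its divisor is supported on the chosen fibres. The possible divisors are then the integral ones of degree zero in the rational span of these fibres (with multiplicities) and the divisors from $G$. They form a computable lattice.
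\bigskip
\noindent
{\bf Lemma 7.2.} {\it Given $e\geq1$ and linear varieties $V,W_1,\ldots,W_s$ over $K$, one can decide whether $V(\Gamma_e)$ lies in $W=W_1\cup\cdots\cup W_s$. The same holds for $V(\Gamma_e)\setminus T(K_1)$.}
\bigskip
\noindent
{\it Proof.} Let $\tau_1,\ldots,\tau_d$ be the embeddings of $K$ over $K_e$ into its normal closure $L$. For $x$ in $T(\Gamma_e)$ put $c(x)=(\tau_1(x)/x,\ldots,\tau_d(x)/x)$. These form a subgroup $C$ of $T(L)^d$ with known generators. For any $c=(c_1,\ldots,c_d)$ in $T^d$ put
$$V_c~=~\bigcap_{j=1}^dc_j^{-1}\tau_j(V).$$
If $c=c(x)$, then $x^{-1}V_c=\bigcap_j\tau_j(x^{-1}V)$ is empty or a linear variety defined over $K_e$. Its points over $K_e$ are therefore dense in it, and they are exactly the $\xi$ in $T(K_e)$ with $x\xi$ on $V$. Hence $V(\Gamma_e)$ lies in $W$ if and only if $V_c\subseteq W$ for all $c$ in $C$. For the second assertion we consider only those $c$ with $c_j\neq1$ for some $\tau_j$ fixing $K_1$. In either case elimination reduces us to deciding whether $C$ meets an explicit constructible set defined over $L$.
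\medskip
For this we use the inequality of Brownawell and Masser [BM] in the following weak form. Suppose that $m$ functions on a curve of genus $g$, with zeros and poles among $s_0$ points, have sum zero but no vanishing proper subsum. Then their quotients have degree at most $m^2(s_0+2g)$.
\medskip
Let $\Delta$ be the finitely generated group spanned by the coordinates of $C$. Its elements have norm 1 from $L$ to $K_e$, so the constants in $\Delta$ are roots of unity of order dividing $[L:K_e]$. Thus $\Delta$ has only finitely many elements of bounded degree, and they can be listed. A polynomial vanishes at $c$ in $C$ exactly when its terms can be partitioned into minimal vanishing subsums. Within each of these the quotients of the monomials lie in a computable finite subset of $\Delta$. So each polynomial equation amounts to a computable finite disjunction of systems of linear equations and congruences, in the exponents of $c$ with respect to the generators of $C$. Boolean combinations of such systems are decidable, and the lemma follows.
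\bigskip
The proof of Theorem 2 is now an algorithm. For $V$ with trivial stabilizer we run two searches together. One looks for $e$ and proper linear subvarieties covering $V(\Gamma_e)$, testing each candidate by Lemma 7.2. The other looks for $\beta$ in $T(K)$ with $\beta^{-1}V$ defined over $k$. By Lemma 5.1(a) at least one succeeds. If the second succeeds first, we search in the same way for the $W$ in (6.1), and Lemma 5.1(b) guarantees that we find them. All the remaining steps in section 6 are explicit. This completes the proof of Theorem 2.
\bigskip
\bigskip
\noindent
{\bf 8. Iterates.} Here $K=k(t_1,\ldots,t_b)$, and we prove Theorem 4.
\bigskip
\noindent
{\bf Lemma 8.1.} {\it Let $f$ lie in $K$. Suppose that for infinitely many $e$ the function $\sigma^e(f)$ is a quotient of polynomials with a bounded number of terms. Then $f$ lies in the field $k(N)$.}
\bigskip
\noindent
{\it Proof.} Take a non-principal ultrafilter on these $e$. The element $z$ with components $\sigma^e(f)$ is fixed by $\G$, and we have
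$$z\sum_jb_jv_j~=~\sum_ia_iu_i,~~~~~\sum_jb_jv_j\neq0, \eqno(8.1)$$
with $a_i,b_j$ in $\tilde k$ and $u_i,v_j$ in $A$. By Lemma 4.1 the equation remains true when both sums are restricted to one class modulo $\Omega^*A_0$. Choose a class for which the inequality also remains true, and divide by a representative. So we may assume that all $u_i,v_j$ lie in $\Omega^*A_0$.
\medskip
Now (8.1) takes place in the ring generated by $\Omega$ and $Q$, which is $\Omega\otimes_kQ$ by Lemma 3.1. Apply to the first factor a $k$-linear map $\Omega\to k$ that does not annihilate $\sum b_jv_j$. This shows that $z$ lies in $\tilde k(A_0)$. By Lemma 3.4, $\sigma^e(f)$ lies in $k(N)$ for almost all $e$. As $\sigma(N)=N$, so does $f$.
\bigskip
Suppose that the number of terms of $\varphi^e$ does not tend to infinity. Then $K\subseteq k(N)$ by Lemma 8.1. So $K\subseteq k(B)$ for some group $B$ between $k^*$ and $N$ with $B/k^*$ finitely generated. By Lemma 2.3 every such $B/k^*$ is a lattice of full rank $b$ in $N/k^*$, and $k(B)$ is the function field of a torus, finite over $K$. For two lattices of full rank Kummer theory gives $k(B)\cap k(B')=k(B\cap B')$. Hence there is a smallest $B$ with $K\subseteq k(B)$.
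\medskip
Then $\sigma(B)$ is the smallest such group for $\sigma(K)$. But $\sigma(K)\subseteq k(B)$, and so $\sigma(B)\subseteq B$. Thus $\sigma$ acts on $k(B)$ through a monomial map $\mu$, and the inclusion of $K$ in $k(B)$ provides $\rho$. This proves Theorem 4.
\bigskip
\bigskip
\noindent
{\bf 9. Limitation results.} We check that $h\leq n-1$ is best possible, that exactness cannot simply be omitted, and that effectivity fails for general submodules of $T(K)$. In each case $K=k(t)$.
\medskip
For the first, take $\sigma(t)=t^2$ and the module generated by $t$ and $1-t$. With $w_i=\sigma^{e_i}(t)$ we have
$$(1-w_1)+w_1(1-w_2)+\cdots+w_1\cdots w_{n-2}(1-w_{n-1})+w_1\cdots w_{n-1}~=~1.$$
The $n$ terms are positive for $0<t<1$, so these solutions are non-degenerate. In the $\Q(X)$-vector space $K^*\otimes_{\Z[X]}\Q(X)$ the image of $t$ is zero. The image $v$ of $1-t$ is not, because the $1-t^{2^e}$ are multiplicatively independent. So our solutions map to the points
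$$(X^{e_1}v,\ldots,X^{e_{n-1}}v,0),$$
which are Zariski dense in a space of dimension $n-1$. But a set $(\pi_0,\ldots,\pi_h)$ maps into an affine subspace of dimension at most $h$. Hence $h=n-1$ is needed in Theorem 3.
\medskip
For the second, take $\sigma(t)=t+1$ and the module generated by $t$. The equation $x+y=2$ has the solutions
$$x={t+m\over t+2m},~~~y={t+3m\over t+2m}~~~~~(m=1,2,\ldots).$$
The zeros and poles of $\pi_0\sigma^e(\pi_1)$ lie in $\Sigma\cup(\Sigma-e)$ for a fixed finite set $\Sigma$. For large $m$ no such set contains all of $-m,-2m,-3m$. So Theorem 3 fails here.
\medskip
For the third we return to $\sigma(t)=t^2$.
\bigskip
\noindent
{\bf Lemma 9.1.} {\it A polynomial $P$ in $\Z[X]$ satisfies $(t-2)^{P(\sigma)}-(t-3)^{P(\sigma)}=1$ if and only if $P=X^e$ for some $e\geq0$.}
\bigskip
\noindent
{\it Proof.} Clearly $X^e$ is a solution and $0$ is not. The polynomials $t^{2^e}-2,~t^{2^e}-3~(e\geq0)$ are pairwise coprime, so a negative coefficient in $P$ would give the left-hand side a finite pole. Let $cX^e$ be the lowest term of $P$. Then the left-hand side has leading term $ct^{P(2)-2^e}$. So $P(2)=2^e$, and $P=X^e$.
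\bigskip
Let $V$ in $\Gm^{2m+2}$ be defined by $x_i-y_i=1~(i=0,\ldots,m)$. Any submodule ${\cal L}$ of $\Z[X]^{m+1}$ gives a finitely generated submodule of $T(K)$, consisting of the points
$$x_i=(t-2)^{P_i(\sigma)},~~~y_i=(t-3)^{P_i(\sigma)}~~~~(i=0,\ldots,m)$$
with $(P_0,\ldots,P_m)$ in ${\cal L}$. By Lemma 9.1 this meets $V$ exactly when ${\cal L}$ contains some $(X^{e_0},\ldots,X^{e_m})$.
\medskip
We now argue as Dong does in [Do]. For $P_i=X^{e_i}$ put $d_i=e_i-e_0$; then $d_1,\ldots,d_m$ range over all integers. Expanding in powers of $X-1$, we see that the congruences
$$P_i\equiv XP_0,~~~~~P_i+P_j\equiv P_l+P_0~~~~~{\rm mod}~(X-1)^2$$
express $d_i=1$ and $d_l=d_i+d_j$ respectively. Similarly
$$P_l-P_i-P_j+P_0~\equiv~(X-1)(P_s-P_0)~~~~~{\rm mod}~(X-1)^3$$
expresses $d_l=d_i+d_j$ together with $d_s=d_id_j$. Any finite system of these congruences defines a submodule ${\cal L}$ with computable generators, and any polynomial equation over $\Z$ can be rewritten as such a system. By the unsolvability of Hilbert's Tenth Problem [Mat], no algorithm decides whether a linear variety meets a given finitely generated submodule of $T(K)$.
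\bigskip
\bigskip
\centerline{\bf References}
\bigskip
\noindent
[AB] B. Adamczewski and J.P. Bell, {\it On vanishing coefficients of algebraic power series over fields of positive characteristic}, Invent. Math. {\bf 187} (2012), 343-393.
\medskip
\noindent
[BGM] J. Bell, D. Ghioca and R. Moosa, {\it Effective isotrivial Mordell-Lang in positive characteristic}, arXiv:2010.08579.
\medskip
\noindent
[BM] W.D. Brownawell and D. Masser, {\it Vanishing sums in function fields}, Math. Proc. Cambridge Philos. Soc. {\bf 100} (1986), 427-434.
\medskip
\noindent
[De] H. Derksen, {\it A Skolem-Mahler-Lech theorem in positive characteristic and finite automata}, Invent. Math. {\bf 168} (2007), 175-224.
\medskip
\noindent
[DM1] H. Derksen and D. Masser, {\it Linear equations over multiplicative groups, recurrences, and mixing I}, Proc. London Math. Soc. {\bf 104} (2012), 1045-1083.
\medskip
\noindent
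[DM2] H. Derksen and D. Masser, {\it Linear equations over multiplicative groups, recurrences, and mixing II}, Indag. Math. {\bf 26} (2015), 113-136.
\medskip
\noindent
[Do] R. Dong, {\it Linear equations with monomial constraints and decision problems in abelian-by-cyclic groups}, arXiv:2406.08480.
\medskip
\noindent
[DS] R. Dong and D. Shafrir, {\it Skolem-Mahler-Lech in rings of positive characteristic: a shorter proof and a multi-dimensional generalization}, arXiv:2609.03127.
\medskip
\noindent
[E] J.-H. Evertse, {\it On sums of $S$-units and linear recurrences}, Compositio Math. {\bf 53} (1984), 225-244.
\medskip
\noindent
[ESS] J.-H. Evertse, H.P. Schlickewei and W.M. Schmidt, {\it Linear equations in variables which lie in a multiplicative group}, Annals of Math. {\bf 155} (2002), 807-836.
\medskip
\noindent
[FZ] C. Fuchs and U. Zannier, {\it Composite rational functions expressible with few terms}, J. Eur. Math. Soc. {\bf 14} (2012), 175-208.
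\medskip
\noindent
[H] E. Hrushovski, {\it The Mordell-Lang conjecture for function fields}, J. Amer. Math. Soc. {\bf 9} (1996), 667-690.
\medskip
\noindent
[L] M. Laurent, {\it \'Equations diophantiennes exponentielles}, Invent. Math. {\bf 78} (1984), 299-327.
\medskip
\noindent
[Mass] D. Masser, {\it Mixing and linear equations over groups in positive characteristic}, Israel J. Math. {\bf 142} (2004), 189-204.
\medskip
\noindent
[Mat] Yu. Matiyasevich, {\it Hilbert's tenth problem}, MIT Press 1993.
\medskip
\noindent
[MS] R. Moosa and T. Scanlon, {\it $F$-structures and integral points on semiabelian varieties over finite fields}, Amer. J. Math. {\bf 126} (2004), 473-522.
\medskip
\noindent
[MW] R. Miles and T. Ward, {\it Mixing actions of the rationals}, Ergodic Theory Dynam. Systems {\bf 26} (2006), 1905-1911.
\medskip
\noindent
[PS] A.J. van der Poorten and H.P. Schlickewei, {\it Additive relations in fields}, J. Austral. Math. Soc. A {\bf 51} (1991), 154-170.
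\medskip
\noindent
[SV] S. Siksek and R. Visser, {\it Curves with few bad primes over cyclotomic $\Z_\ell$-extensions}, arXiv:2302.02514.
\medskip
\noindent
[SW] K. Schmidt and T. Ward, {\it Mixing automorphisms of compact groups and a theorem of Schlickewei}, Invent. Math. {\bf 111} (1993), 69-76.

\end
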